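# Rigidity of Profiles in Flows of Mixed Type and Applications to the Transonic Controversy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study steady plane potential flows past a smooth profile that are subsonic at infinity and have a supersonic region. We prove a rigidity estimate for the profile: near a supersonic point, each higher derivative of its curvature is controlled by a norm whose weight vanishes at that point. It follows that, for a residual set of smooth profiles, every flow with a \(C^2\) velocity field and a stagnation point on the profile has Mach number at most one everywhere. The same residual set works for all subsonic free streams and all circulations. No flow is assumed close to a given one, and the sonic line may touch the profile to any order. The proof differentiates the equation of mixed type and uses a multiplier that stays coercive across the sonic line and up to its ends.

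## 1 Introduction and the main results

The equation of steady potential flow is elliptic where the flow is subsonic and hyperbolic where it is supersonic. Above a critical free-stream speed, a supersonic pocket forms on the profile. The transonic controversy concerns whether such a flow can be free of shocks. Frankl [7], Busemann [4] and Guderley [11] argued that this happens only for exceptional profiles; see [3] for an account. The following results are classical.

- For free-stream speeds below a critical value, smooth subsonic flows exist [2, 18].
- Special profiles do carry shock-free transonic flows, and can be designed by the hodograph method [1].
- A given shock-free transonic flow is destroyed by suitable changes of the profile inside the supersonic pocket. This is Morawetz's theorem [14].

Morawetz's theory is perturbative. It starts from a flow with a regular pocket and excludes flows near it. It leaves open whether a typical profile carries a shock-free flow of some other shape, or at some other Mach number or angle of attack. To our knowledge this global question has not been answered.

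This paper has two aims:

- **A rigidity estimate** for every profile that carries a transonic flow of class \(C^2\).
- **Generic nonexistence** of such flows, for all free streams at once.

The method has a parallel in the work of Chen and Yao [5] on shells whose curvature changes sign. They differentiate the strain equations, find that the derived fields solve a system of the same form, and estimate both systems with one first-order operator adapted to the parabolic curve. Here the sonic line replaces the parabolic curve. The new difficulty is that this line depends on the solution and meets the boundary, possibly with infinite order of contact.

**Flow assumptions.** Fix \(\gamma>1\). The density and Mach number at speed \(q<\sqrt{2/(\gamma-1)}\) are
\[
\rho=\Big(1-\frac{\gamma-1}{2}q^2\Big)^{1/(\gamma-1)},\qquad M=q\rho^{(1-\gamma)/2}.
\]
The sonic speed is \(q_*=\sqrt{2/(\gamma+1)}\).

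A *profile* is a \(C^\infty\) embedding \(\beta:S^1\to\mathbb R^2\). Let \(\Gamma\) be its image, \(E\) the exterior domain and \(\nu\) the unit normal. Let \(\kappa\) be the curvature, positive on convex parts, and \(\kappa^{(k)}\) its \(k\)th derivative in arc length \(s\). A *flow* past \(\Gamma\) is a field \(\mathbf u\in C^2(\overline E,\mathbb R^2)\), with \(q=|\mathbf u|<\sqrt{2/(\gamma-1)}\), such that
\[
\operatorname{div}(\rho\mathbf u)=0,\quad \operatorname{curl}\mathbf u=0\quad\text{in }E,\qquad \mathbf u\cdot\nu=0\quad\text{on }\Gamma, \tag{1.1}
\]
\[
\limsup_{|z|\to\infty}q(z)<q_*,\qquad \min_\Gamma q\le q_*. \tag{1.2}
\]
The last condition only excludes flows that are supersonic along the whole profile. It holds if \(\Gamma\) contains a stagnation point, and hence whenever the circulation is zero.

Definition 2.1 says when a flow has *size at most \(L\)* at a supersonic point of \(\Gamma\). This is a collection of \(C^2\) bounds, and it always holds for some \(L\).

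**Theorem 1.1.** *Let \(k\ge2\) and \(L,B\ge1\). There is \(C=C(\gamma,k,L,B)\) with the following property. If \(\|\kappa\|_{C^{k-1}}\le B\), and a flow past \(\Gamma\) has size at most \(L\) at a supersonic point \(P_0\in\Gamma\), then*
\[
\int_\Gamma|\kappa^{(k)}|^2\,ds\le C\Big(1+\int_\Gamma \operatorname{dist}_\Gamma(\cdot,P_0)^2\,|\kappa^{(k)}|^2\,ds\Big). \tag{1.3}
\]

The proof also gives regularity.

**Theorem 1.2.** *Every flow is \(C^\infty\) near each of its supersonic points, including those on \(\Gamma\).*

**Application to the transonic controversy.** With the \(C^\infty\) topology, the profiles form a Baire space.

**Theorem 1.3.** *There is a dense \(G_\delta\) set of profiles for which every flow satisfies \(M\le1\) on \(\overline E\).*

The strictly convex profiles form an open set, so the theorem also holds within that class. It does not decide the question for a particular profile such as the circle. Nor does it cover velocity fields that are less regular than \(C^2\), or flows that are supersonic on all of \(\Gamma\).

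Section 2 describes the supersonic region. Section 3 proves the three theorems.

### 1.1 Overview of the Proof Strategy

Take the potential \(x\) and the stream function \(y\) as coordinates. We first show that a pocket is a region \(0\le y<h(x)\), and that the speed decreases strictly in \(y\) there. This plays the role of the hypothesis in [5] that the curvature has nonzero gradient on the parabolic curve.

Characteristics bounce between the profile and the sonic line and accumulate at both ends of the pocket. A wave of frequency \(\xi\) approximately preserves \(h^{3/2}\xi\), so its frequency tends to infinity at either end. Regularity of the flow therefore imposes conditions from both sides.

To express this, we differentiate the equation \(k\) times and apply a multiplier whose \(x\)-component changes sign at \(P_0\). This sign change produces the weight in (1.3). The terms of size \(h'/h\) cannot be treated as errors, and we choose the multiplier so that they cancel. What remains has size \(1+h'^2h^{-1/2}\), which is integrable however \(h\) vanishes. Finally, a small bump at \(P_0\) violates (1.3), and Baire's theorem applies.

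Several ingredients are borrowed. The multiplier method is due to Friedrichs [8] and Morawetz [14]. Lemma 2.1 is a form of the Nikolskii–Taganov monotonicity law [15]. We prove it with Lax's Riccati equation [13]; for the behavior at sonic points, compare [9, 19]. Integration over the scale of a mollifier follows Hörmander [12]. The multiplier is an escape function in the sense of [6]. Regularity from two sides, a localized perturbation and Baire category were recently combined in [17] for isometric immersions.

## 2 The supersonic region

Write \(\mathbf u=qe^{i\theta}\). The stream function \(\psi\) is single valued, and we take \(\psi=0\) on \(\Gamma\). Where \(q>0\), the local potential \(\varphi\) and \(\psi\) are coordinates, with
\[
dz=q^{-1}e^{i\theta}(d\varphi+i\rho^{-1}d\psi). \tag{2.1}
\]
The vector fields \(\partial_\varphi,\partial_\psi\) are globally defined on \(\{q>0\}\). Set
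\[
\sigma=\int_q^{q_*}\frac{\rho(q')}{q'}\,dq',\qquad K(\sigma)=\frac{1-M^2}{\rho^2}.
\]
Then \(K(0)=0\) and \(K'=(\gamma+1)M^4\rho^{-3}>0\). The flow is supersonic exactly where \(\sigma<0\). Since (2.1) is closed,
\[
\theta_\varphi=-\sigma_\psi,\qquad \theta_\psi=K\sigma_\varphi,\qquad \sigma_{\psi\psi}+(K\sigma_\varphi)_\varphi=0. \tag{2.2}
\]
These equations are unchanged when \((\psi,\theta)\) is replaced by \((-\psi,-\theta)\).

By (1.2), the set \(S=\{q\ge q_*\}\) is compact. Let \(S^+\) consist of the points of \(S\cap E\) with \(\psi\ge0\), together with the points of \(S\cap\Gamma\) near which \(\psi>0\) in \(E\). Define \(S^-\) with the opposite signs. Then \(S=S^+\cup S^-\).

**Lemma 2.1.** *We have \(\pm\sigma_\psi>0\) on \(S^\pm\). Every supersonic point is joined to \(\Gamma\) by a supersonic arc of an equipotential.*

*Proof.* It suffices to consider \(S^+\). A curve that starts in \(S^+\) and along which \(\psi\) increases cannot return to \(\Gamma\).

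**Step 1.** Where \(\sigma<0\), put
\[
X_\pm=\partial_\psi\pm\sqrt{-K}\,\partial_\varphi,\qquad Z_\pm=(-K)^{1/4}X_\mp\sigma .
\]
A computation from (2.2) gives
\[
X_\pm Z_\pm=-\tfrac14K'(\sigma)(-K)^{-5/4}Z_\pm^2. \tag{2.3}
\]
Follow \(X_\pm\) from a supersonic point of \(S^+\). Since \(\psi\) and \(X_\pm\) are bounded on \(S\), the curve ends at a sonic point, at a finite value \(\psi_1\). Along it \(-K\le C(\psi_1-\psi)\), so the coefficient in (2.3) is not integrable. If \(Z_\pm\) were initially negative, then \(1/Z_\pm\) would reach zero before \(\psi_1\), which is impossible. Thus \(Z_\pm\ge0\), and so \(\sigma_\psi\ge0\), at the supersonic points of \(S^+\).

**Step 2.** Follow \(\partial_\psi\) from a sonic point \(P\in S^+\). By Step 1, \(\sigma\) is nondecreasing wherever it is negative. Hence \(\sigma\ge0\) on this curve, and \(\sigma_\psi(P)\ge0\).

Suppose that \(\sigma_\psi(P)=0\). Locally on the curve,
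\[
\sigma_{\psi\psi}=-K\sigma_{\varphi\varphi}-K'\sigma_\varphi^2\le C\sigma .
\]
Gronwall's inequality and continuation give \(\sigma\equiv0\) on the whole forward curve. The curve then stays in \(S\) while \(\psi\to\infty\), a contradiction. Thus \(\sigma_\psi(P)>0\).

**Step 3.** By Step 2, \(Z_\pm>0\) near the sonic end of each curve in Step 1. By uniqueness for (2.3), \(Z_\pm>0\) on the whole curve. This proves the first assertion.

In particular \(S^+\cap S^-=\emptyset\), so \(\psi\ne0\) on \(S\cap E\). Now follow \(-\partial_\psi\) from a supersonic point with \(\psi>0\). Since \(\sigma\) decreases, the curve remains supersonic until \(\psi=0\), and there it lies on \(\Gamma\). ∎

Let \(P_0\in\Gamma\) be supersonic. We may assume that \(P_0\in S^+\). By (1.2), the component of \(P_0\) in \(\Gamma\cap\{q>q_*\}\) is an open arc with sonic ends. Put \(x=\varphi-\varphi(P_0)\), which runs over an interval \((x_-,x_+)\) on this arc, and put \(y=\psi\).

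By following the equipotentials from the closed arc, we regard \(\sigma\) as a \(C^2\) function of \((x,y)\). Lemma 2.1 and the implicit function theorem show that \(\sigma\) first vanishes at \(y=h(x)\), where
\[
h\in C^2[x_-,x_+],\qquad h>0\ \text{ on }(x_-,x_+),\qquad h(x_\pm)=0 .
\]
Since \(d\theta/ds=-\kappa\) on the arc, (2.2) gives
\[
\sigma_{yy}+(K\sigma_x)_x=0,\qquad \sigma_y(x,0)=\frac{\kappa(s(x))}{q},\qquad s'(x)=\frac1q . \tag{2.4}
\]
For \(L\ge1\), let
\[
D_\alpha=\{(x,y):\ x_-<x<x_+,\ 0<y<(1+\alpha/L)h(x)\}.
\]

**Definition 2.1.** The flow has *size at most \(L\)* at \(P_0\) if \(\sigma\) is defined on \(\overline{D_1}\) and
\[
x_+-x_-\le L,\quad h(0)\ge1/L,\quad \|\sigma\|_{C^2(D_1)}\le L,\quad \min(\sigma_y,q,\rho)\ge1/L\ \text{ on }D_1 .
\]

By Lemma 2.1 and compactness, this holds for all large \(L\). Fix such an \(L\). Then \(\|h\|_{C^2}\le C\). From now on \(K\) denotes the function \(K(\sigma(x,y))\), and
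\[
\omega=1+h'^2h^{-1/2}.
\]

**Lemma 2.2.** *With constants depending only on \(\gamma\) and \(L\),*
\[
\int_{x_-}^{x_+}\omega\,dx\le C,\quad \omega\le Ch^{-1/2},\quad |\omega'|\le C\frac{\omega}{h},\quad (|h'|+h)^2\le C\omega h^{1/2}. \tag{2.5}
\]
*On \(D_1\), both \(K_y\) and \(K/(y-h)\) lie between positive constants, and*
\[
|K_x|\le C(|h'|+h),\qquad |yK_y-K|+\Big|K_x+\frac{h'}h(yK_y-K)\Big|\le Ch. \tag{2.6}
\]
*For \(d>0\), the function \(\sigma\) is smooth on \(D_{1/2}\cap\{y\ge(1+d/2)h\}\), and there*
\[
|\partial_x^i\partial_y^j\sigma|\le C(d,i,j)\,h^{1-3i/2-j}. \tag{2.7}
\]

*Proof.* Integration by parts gives \(\int h'^2h^{-1/2}=-2\int h^{1/2}h''\). The other bounds in (2.5) follow from \(\|h\|_{C^2}\le C\).

Write \(K=(y-h)g\). The function \(g\) is an average of \(K_y=K'(\sigma)\sigma_y\), so it is bounded below and bounded in \(C^1\). Then (2.6) follows from
\[
K_x=-h'g+(y-h)g_x,\qquad yK_y-K=hg+y(y-h)g_y .
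\]

For (2.7), fix a point \((x_1,y_1)\) of the stated region and put \(h_1=h(x_1)\). The function
\[
\Sigma(X,Y)=h_1^{-1}\sigma(x_1+h_1^{3/2}X,\ y_1+h_1Y)
\]
is bounded in \(C^2\) on a square whose size depends only on \(d,L\). On that square it solves the uniformly elliptic equation
\[
\Sigma_{YY}+\big(h_1^{-1}K(h_1\Sigma)\Sigma_X\big)_X=0 .
\]
The interior Schauder estimates [10, Chapter 6] bound all its derivatives at the origin. ∎

By (2.5), each of \(h\) and \(\omega\) varies by at most a fixed factor on an interval of length \(c_0h^{3/2}\), if \(c_0\) is small.

**Lemma 2.3.** *Let \(I\) be an interval of length \(\ell\), let \(|v|\le L\) on \(I\), and let \(n=n_1+\dots+n_r\le p\). Then*
\[
\Big\|\prod_{i=1}^r v^{(n_i)}\Big\|_{L^2(I)}\le C\big(\ell^{\,p-n}\|v^{(p)}\|_{L^2(I)}+\ell^{1/2-n}\big).
\]

*Proof.* The case \(p=0\) is trivial. Otherwise, rescale to \(\ell=1\). The Gagliardo–Nirenberg inequality [16] gives
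\[
\|v^{(i)}\|_{L^{2p/i}}\le C\|v\|_\infty^{1-i/p}\|v\|_{H^p}^{i/p},\qquad 0\le i\le p .
\]
Apply Hölder's inequality and the bound \(\|v\|_{H^p}\le C(\|v\|_\infty+\|v^{(p)}\|_{L^2})\). ∎

## 3 Proofs of the main results

For \(k\ge2\), put \(N=3k+\frac92\) and \(U=\partial_x^k\sigma\), and define
\[
I_k=\int_{D_{1/2}}\omega h^{N-2}U^2\,dx\,dy+\int_{x_-}^{x_+}\omega h^{N-1}\big(\partial_x^k\sigma(x,0)\big)^2dx .
\]
Derivatives are taken in the sense of distributions, and \(I_k=\infty\) unless they are locally in \(L^2\). Clearly \(I_2\le C\).

In the next two statements we assume that
\[
I_k\le B,\qquad \|\kappa\|_{C^{k-1}}\le B. \tag{3.1}
\]
Constants may depend on \(\gamma,L,k,B\).

**Lemma 3.1.** *We have*
\[
\partial_x^k(K\sigma_x)_x=KU_{xx}+(k+2)K_xU_x-F, \tag{3.2}
\]
\[
\partial_x^k\sigma_y=rU+G+R\quad\text{on }y=0, \tag{3.3}
\]
*where \(G=q^{-k-1}\kappa^{(k)}(s(x))\), \(\|r\|_{C^1}\le C\), and*
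\[
\int_{D_{1/4}}\omega h^{N-2}F^2\,dx\,dy+\int_{x_-}^{x_+}\omega h^{N-2}R^2\,dx\le C. \tag{3.4}
\]

*Proof.* Differentiate (2.4) by the chain rule. This is justified on almost every horizontal line, and on \(y=0\), by approximation in \(C^2\cap H^k_{\rm loc}\). We get \(r=\kappa\, d(q^{-1})/d\sigma\).

Both \(F\) and \(R\) are sums of products \(\prod\partial_x^{j_i}\sigma\) with bounded coefficients. In \(F\) we have \(\sum j_i=k+2\) and \(j_i\le k\). In \(R\) we have \(\sum j_i\le k\) and \(j_i\le k-1\).

Factors with \(j_i=1\) are bounded. Write the others as derivatives of \(v=\sigma_{xx}\). Their total order is at most \(k-2\) in \(F\), and at most \(k-3\) in \(R\). On a horizontal interval \(I\) of length \(\ell=c_0h^{3/2}\), Lemma 2.3 with \(p=k-2\) gives
\[
\|F\|_{L^2(I)}\le C\big(\|U\|_{L^2(I)}+\ell^{5/2-k}\big),\qquad
\|R\|_{L^2(I)}\le C\big(\ell\|U\|_{L^2(I)}+\ell^{5/2-k}\big).
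\]
Intervals centered in \(D_{1/4}\) lie in \(D_{1/2}\) if \(c_0\) is small. Square, multiply by \(\omega h^{N-2}\), sum over a covering with bounded overlap and, for \(F\), integrate in \(y\). Since \(h^{N-2}\ell^{4-2k}\le Ch^{17/2}\), (3.4) follows from (3.1) and (2.5). ∎

**Proposition 3.1.** *Under (3.1), \(U_y\) is in \(L^2\) on the part of \(D_{1/2}\) over each compact subinterval of \((x_-,x_+)\), and*
\[
I_{k+1}+\int_{x_-}^{x_+}h^{N+1}G^2\,dx\le C\Big(1+\int_{x_-}^{x_+}x^2G^2\,dx\Big). \tag{3.5}
\]

*Proof.* Fix a smooth function \(\chi\), supported in \((-1,1)\), with \(0\le\chi\le1\) and \(\chi=1\) on \([-\frac12,\frac12]\). We shall choose \(h_0,\zeta,\lambda,d,\tau_0\), in this order. A further parameter \(\delta\) will tend to zero, and no constant \(C\) depends on it.

**Step 1. Regularization.** Take \(j\in C_0^\infty(-1,1)\) with \(\int j=1\). Put \(j_t(z)=t^{-1}j(z/t)\) and \(V=j_t*U\), where the convolution is in \(x\). A dot denotes \(t\partial_t\). Let \(\tau=t\,h(x)^{-3/2}\) and
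\[
D=\{0<y<(1+d)h\},\qquad \mathcal O=\{(x,y,t):(x,y)\in D,\ 0<\tau<\tau_0\},
\]
with \(d\le 1/(8L)\). Let \(\mathcal O_0\) be the face \(y=0\) of \(\mathcal O\). We use the measures \(dx\,dy\,dt/t\) on \(\mathcal O\) and \(dx\,dt/t\) on \(\mathcal O_0\).

Given \(d\), choose \(\tau_0\) so small that the segments \([x-t,x+t]\times\{y\}\) lie in \(D_{1/4}\). We also require that they lie above the graph of \((1+d/2)h\) when \(y=(1+d)h(x)\).

The functions \(V=j_t^{(k)}*\sigma\) and \(\dot V\) are \(C^2\) in \((x,y)\), and
\[
|V|+|\dot V|\le Ct^{2-k},\qquad |\nabla V|+|\nabla\dot V|\le Ct^{1-k}. \tag{3.6}
\]
Write \(\langle f\rangle\) for the average of \(|f|\) over \([x-t,x+t]\). Since \(K\) is \(C^2\),
\[
K(x-z,y)-K(x,y)=-zK_x(x,y)+\varrho,\qquad |\partial_z^i\varrho|\le C|z|^{2-i}\quad(0\le i\le2).
\]
Also \((zj_t)'=-t\partial_tj_t\). Integration by parts in \(z\) therefore gives
\[
j_t*(KU_{xx})=KV_{xx}+K_x\dot V_x+O(\langle U\rangle),\qquad j_t*(K_xU_x)=K_xV_x+O(\langle U\rangle).
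\]
Thus (2.4), (3.2) and (3.3) become
\[
V_{yy}+(KV_x)_x+K_x\big((k+1)V_x+\dot V_x\big)=\mathcal F\quad\text{in }\mathcal O, \tag{3.7}
\]
\[
V_y=rV+G_t+\mathcal R\quad\text{on }\mathcal O_0. \tag{3.8}
\]
Here \(G_t=j_t*G\), \(|\mathcal F|\le C(\langle U\rangle+\langle F\rangle)\), and \(|\mathcal R|\le C(\langle R\rangle+t\langle U\rangle)\).

Define
\[
\Phi(\tau)=\frac{\tau^{2k}}{(1+\tau)^{4k}},\qquad W=h^N\Phi(\tau/\delta),
\]
\[
e=V_y^2+hV_x^2,\qquad f=h^{-1}\big(|V|+|\dot V|+|\mathcal F|\big).
\]
We claim that
\[
\int_{\mathcal O}\omega Wf^2+\int_{\mathcal O_0}\omega W\big(h^{-1}(V^2+\dot V^2)+h^{-2}\mathcal R^2\big)\le C. \tag{3.9}
\]
Indeed, \(|V|+|\dot V|\le C\langle U\rangle\). For fixed \(\tau\), the averaging operator is bounded in \(L^2\) with any weight \(\omega h^p\), because this weight varies by a bounded factor on each segment. Now use (3.1), (3.4) and the fact that \(\int\Phi(\tau/\delta)\,d\tau/\tau\) does not depend on \(\delta\).

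By (3.6),
\[
We\le C\,\Phi(\tau/\delta)\,\tau^{2-2k}h^{15/2}. \tag{3.10}
\]
For fixed \(\delta\), (3.6) and (3.9) make all the integrals below absolutely convergent, and remove the boundary terms at \(t=0\). By (3.10), the region \(\tau\ge\tau_0/2\) contributes at most \(C\) to the integrals of \(h^{-1}We\) over \(\mathcal O\) and \(\mathcal O_0\).

**Step 2. The multiplier identity.** Put
\[
w=\chi(\tau/\tau_0)W,\qquad w_*=(k+\tfrac32)w-\tfrac12\dot w,\qquad \eta=\chi(h/h_0)\frac{h'}h .
\]
Then \(|w|+|\dot w|+|\ddot w|\le CW\). The choice of \(N\) gives
\[
w_x=3\frac{h'}{h}\,w_*. \tag{3.11}
\]
Let
\[
m=\sinh\Big(\lambda\int_0^x\omega\Big),\qquad n=\cosh\Big(\lambda\int_0^x\omega\Big),\qquad Y=\frac yh .
\]
For a smooth function \(\zeta\) on \([0,2]\), define \(\mathcal MV=aV_x+bV_y+cV\), where
\[
a=mw,\qquad b=2m\eta y\,w_*+n\omega hw\,\zeta(Y),\qquad c=\tfrac12m\eta w_* .
\]
For each \(t\), these coefficients vanish near \(x_\pm\). Put \(\mu=K_xb\).

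Multiply (3.7) by \(\mathcal MV\) and integrate over \(\mathcal O\). For the terms containing \(\dot V_x\), use
\[
2\dot V_xV_x=t\partial_t(V_x^2),\qquad
2\dot V_xV_y=t\partial_t(V_xV_y)+(\dot VV_y)_x-(\dot VV_x)_y,
\]
and integrate \(cK_xV\dot V_x\) by parts in \(x\). The result is
\[
\int_{\mathcal O}(\mathcal Q+\mathcal E)+\int_{\mathcal O_0}\mathcal B=\int_{\mathcal O}\mathcal F\,\mathcal MV+\mathcal T. \tag{3.12}
\]
Here \(\mathcal T\) collects the boundary terms on \(y=(1+d)h\), and
\[
\begin{aligned}
\mathcal Q={}&\tfrac12(a_x-b_y)(V_y^2-KV_x^2)-c\,(V_y^2+KV_x^2)\\
&+\big(mw_*K_x+\tfrac12bK_y\big)V_x^2+\big((k+1)\mu-\tfrac12\dot\mu-b_xK\big)V_xV_y,\\
\mathcal E={}&\big((k+1)cK_x-c_xK\big)VV_x-\dot V(cK_xV)_x-\tfrac12\dot V(\mu_xV_y-\mu_yV_x),\\
\mathcal B={}&-\tfrac12b\,(V_y^2-KV_x^2)-(aV_x+cV)V_y+\tfrac12\mu\dot VV_x .
\end{aligned}
\]

**Step 3. Positivity.** Consider \(\tau\le\tau_0/2\), where \(w=W\). By (3.11),
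\[
\tfrac12(a_x-b_y)=\tfrac12\omega nw(\lambda-\zeta')+c+\tfrac32m\Big(\frac{h'}h-\eta\Big)w_* .
\]
The function \(h'/h-\eta\) is bounded. The terms \(cV_y^2\) in \(\mathcal Q\) cancel. The remaining singular terms in the coefficient of \(V_x^2\) add up to
\[
mw_*\big(K_x+\eta(yK_y-K)\big),
\]
which is \(O(nwh)\) by (2.6).

By (2.5), \(|\eta'|+|\eta h'/h|\le C\omega h^{-3/2}\). It follows that
\[
b_x=\lambda\omega nw\,\Theta+O(\omega h^{-1/2}nw),\qquad \Theta=2\eta y\frac{w_*}{w}+\frac mn\,\omega h\zeta,
\]
and that \(|\mu|+|\dot\mu|\le C\omega h^{1/2}nw\). These constants do not depend on \(\lambda\). Therefore
\[
\frac{2\mathcal Q}{\omega nw}=(\lambda-\zeta')(V_y^2-KV_x^2)+h\zeta K_yV_x^2-2\lambda K\Theta V_xV_y+\mathcal Q', \tag{3.13}
\]
where
\[
|\mathcal Q'|\le C_1e+C_2h^{1/2}|V_x||V_y| .
\]
The constant \(C_1\) is independent of \(\zeta\) and \(\lambda\), and \(C_2\) is independent of \(\lambda\). Moreover,
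\[
|K|^{1/2}|\Theta|\le C_0\big(h_0^{1/2}+|\zeta||Y-1|^{1/2}\big),
\]
with \(C_0\) independent of \(h_0,\zeta,\lambda\).

Fix \(h_0\) with \(C_0h_0^{1/2}\le\frac14\). Next take a constant \(\Lambda\) with \(\Lambda K_y\ge C_1+3\) on \(D_1\). Choose \(\zeta\) and \(d_1>0\) so that
\[
\zeta(0)<0,\qquad \zeta=\Lambda\ \text{ for }|Y-1|\le d_1,\qquad C_0|\zeta||Y-1|^{1/2}\le\tfrac14 .
\]
The third term in (3.13) is then at most \(\frac\lambda2(V_y^2+|K|V_x^2)\) in absolute value. Hence (3.13) is bounded below by
\[
\Big(\frac\lambda2-C_3\Big)V_y^2+\Big[-(\lambda-\zeta')K-\frac\lambda2|K|+h\zeta K_y-(C_1+1)h\Big]V_x^2,
\]
with \(C_3\) independent of \(\lambda\).

For \(1-d_1\le Y\le1\), the bracket is at least \(2h\). For \(Y\le1-d_1\), the ratio \(-K/h\) has a positive lower bound. We may thus fix \(\lambda\ge2C_3+2\) so large that the bracket is at least \(2h\) there too. For \(1\le Y\le1+d\), with \(d\le d_1\), the bracket is at least \(2h-\frac32\lambda|K|\). This is at least \(h\) once \(d\) is small. Fix such a \(d\), and then fix \(\tau_0\). We have proved
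\[
\mathcal Q\ge\tfrac12\omega We\qquad\text{for }\tau\le\tau_0/2. \tag{3.14}
\]

**Step 4. The interior errors.** All parameters except \(\delta\) are now fixed. By (2.5), \(n\le C\). Since \(\omega\) is bounded on a fixed neighborhood of \(0\), we also have \(|m|\le C|x|\). Throughout \(\mathcal O\),
\[
|a|+|b|\le CW,\qquad |a_x|+|c|\le Ch^{-1}W,
\]
\[
h|c_x|+|cK_x|+|\nabla\mu|\le C\omega h^{-1/2}W .
\]
These bounds give
\[
|\mathcal E|+|\mathcal F\,\mathcal MV|\le C\omega Wf\,(e^{1/2}+f).
\]
Also \(|\mathcal Q|\le Ch^{-1}We\), so the region \(\tau\ge\tau_0/2\) is covered by (3.10).

On \(y=(1+d)h\), the integrand of \(\mathcal T\) is bounded by
\[
Ch^{-1}W\big(e+h^{-2}(V^2+\dot V^2)\big).
\]
By (2.7), this is at most \(Ch^{7/2}\Phi(\tau/\delta)\). Thus \(|\mathcal T|\le C\). Using (3.9), (3.14) and Young's inequality in (3.12), we obtain
\[
\frac14\int_{\mathcal O}\omega We+\int_{\mathcal O_0}\mathcal B\le C. \tag{3.15}
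\]

**Step 5. The terms on the profile.** On \(\mathcal O_0\) we have \(b=\zeta(0)n\omega hw\), and \(-K\) is comparable to \(h\). Since \(\zeta(0)<0\), the first term of \(\mathcal B\) is at least \(c_0\omega hwe\). By (3.10), replacing \(w\) by \(W\) in its integral costs at most \(C\).

Since \(|\mu|\le C\omega hW\) on \(\mathcal O_0\), for every \(\varepsilon>0\) we have
\[
|\mu\dot VV_x|\le\varepsilon\,\omega hWe+C_\varepsilon\,\omega h^{-1}W\dot V^2 .
\]
In the middle term of \(\mathcal B\), substitute (3.8). Integration by parts in \(x\) and (3.9) give
\[
\Big|\int_{\mathcal O_0}(aV_x+cV)\,rV\Big|=\Big|\int_{\mathcal O_0}\big(cr-\tfrac12(ar)_x\big)V^2\Big|\le C\int_{\mathcal O_0}h^{-1}WV^2\le C .
\]
Finally, \(|a|+h|c|\le C|m|W\), so
\[
|(aV_x+cV)(G_t+\mathcal R)|\le\varepsilon hWe+WV^2+C_\varepsilon h^{-2}W\big(x^2G_t^2+\mathcal R^2\big).
\]
Choose \(\varepsilon\) small. Then (3.9) and (3.15) imply
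\[
\int_{\mathcal O}\omega We+\int_{\mathcal O_0}\omega hWe\le C\Big(1+\int_{\mathcal O_0}h^{-2}Wx^2G_t^2\Big). \tag{3.16}
\]

**Step 6. Passage to the limit.** Substitute \(t=\delta t'\). Then \(W=h^N\Phi(t'h^{-3/2})\) does not depend on \(\delta\), and the range of \(t'\) increases to \((0,\infty)\) as \(\delta\to0\).

The function \(G\) is bounded and continuous, so dominated convergence applies on the right of (3.16). On the left, \(V\to U\) in distributions. The same holds for \(V\) and \(V_y\) on \(y=0\), with limits \(\partial_x^k\sigma(\cdot,0)\) and \(\partial_x^k\sigma_y(\cdot,0)\). Weak lower semicontinuity on compact sets, followed by integration in \(t'\), gives
\[
\int_D\omega h^N(U_y^2+hU_x^2)+\int_{y=0}\omega h^{N+1}\big((\partial_x^k\sigma_y)^2+h(\partial_x^{k+1}\sigma)^2\big)
\le C\Big(1+\int x^2G^2\,dx\Big).
\]
On \(D_{1/2}\setminus D\), (2.7) gives \(h^N(U_y^2+hU_x^2)\le C\). Since \(N\) increases by \(3\) when \(k\) increases by \(1\), this proves the bound for \(I_{k+1}\) and the assertion about \(U_y\). The bound for \(G\) follows from (3.3), (3.1) and (3.4). ∎

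**Proof of Theorem 1.1.** Start from \(I_2\le C\) and apply Proposition 3.1 at the orders \(2,\dots,k-1\). At these orders \(G\) is bounded in terms of \(B\) and \(L\). Hence \(I_k\le C(\gamma,k,L,B)\). One more application gives
\[
\int_{x_-}^{x_+}h^{N+1}|\kappa^{(k)}|^2\,dx\le C\Big(1+\int_{x_-}^{x_+}x^2|\kappa^{(k)}|^2\,dx\Big). \tag{3.17}
\]
We have \(h\ge1/(2L)\) on an interval \(|x|\le c_0\), and \(dx=q\,ds\) with \(q\) bounded above and below. Thus the left side controls \(\int|\kappa^{(k)}|^2ds\) over a fixed neighborhood of \(P_0\). Also \(|x|\le C\operatorname{dist}_\Gamma(\cdot,P_0)\) on the supersonic arc. Outside that neighborhood the weight in (1.3) is bounded below, so (1.3) follows. ∎

**Proof of Theorem 1.2.** By Lemma 2.1, every supersonic point lies in a pocket of the form considered above. By induction, Proposition 3.1 shows that \(\partial_x^k\sigma\) and \(\partial_x^k\sigma_y\) are locally in \(L^2\), up to \(y=0\), for every \(k\). Hence all \(x\)-derivatives of \(\sigma\) are continuous. The equation \(\sigma_{yy}=-(K\sigma_x)_x\) then gives all the other derivatives. By (2.2) and (2.1), the angle \(\theta\) and the change of coordinates are smooth as well. ∎

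**Proof of Theorem 1.3.** Let \(\{\vartheta_i\}\) be a countable dense subset of \(S^1\). For integers \(L\ge1\), let \(\mathcal P_{i,L}\) be the set of profiles \(\beta\) that carry a flow which is supersonic at \(\beta(\vartheta_i)\) and has size at most \(L\) there. By Lemma 2.1, a flow with a supersonic point is supersonic on an open arc of the profile. Its profile therefore belongs to some \(\mathcal P_{i,L}\). It suffices to show that each \(\mathcal P_{i,L}\) is nowhere dense.

Let \(\mathcal U\) be a nonempty open set of profiles, and take \(\beta_0\in\mathcal U\), with unit normal \(\nu_0\). Choose \(k\ge2\) so that \(\mathcal U\) contains all profiles sufficiently close to \(\beta_0\) in \(C^{k+1}\). Put
\[
\beta_\varepsilon(\vartheta)=\beta_0(\vartheta)+\varepsilon^{k+5/4}\chi\Big(\frac{\vartheta-\vartheta_i}{\varepsilon}\Big)\nu_0(\vartheta).
\]
Then \(\|\beta_\varepsilon-\beta_0\|_{C^{k+1}}=O(\varepsilon^{1/4})\). For small \(\varepsilon\) we thus have \(\beta_\varepsilon\in\mathcal U\) and \(\|\kappa_\varepsilon\|_{C^{k-1}}<B\), with \(B\) independent of \(\varepsilon\).

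The function \(\kappa^{(k)}\) is a nonvanishing multiple of the normal component of \(\beta^{(k+2)}\), plus a smooth function of the lower derivatives of \(\beta\). Hence
\[
\kappa_\varepsilon^{(k)}=g_\varepsilon\,\varepsilon^{-3/4}\chi^{(k+2)}\Big(\frac{\vartheta-\vartheta_i}{\varepsilon}\Big)+O(1),
\]
where \(|g_\varepsilon|\) lies between positive constants. Consequently
\[
\int|\kappa_\varepsilon^{(k)}|^2\,ds\ge c_0\varepsilon^{-1/2},\qquad
\int\operatorname{dist}\big(\cdot,\beta_\varepsilon(\vartheta_i)\big)^2|\kappa_\varepsilon^{(k)}|^2\,ds\le C .
\]
For small \(\varepsilon\), the profile \(\beta_\varepsilon\) violates (1.3) with the constant \(C(\gamma,k,L,B)\) and \(P_0=\beta_\varepsilon(\vartheta_i)\). This violation and the bound \(\|\kappa\|_{C^{k-1}}<B\) both persist under small changes in \(C^{k+2}\). By Theorem 1.1, a neighborhood of \(\beta_\varepsilon\) is disjoint from \(\mathcal P_{i,L}\).

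Thus each \(\mathcal P_{i,L}\) is nowhere dense. By Baire's theorem, the complement of \(\bigcup_{i,L}\overline{\mathcal P_{i,L}}\) is the required dense \(G_\delta\) set. ∎
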